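\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\S}{\mathcal{S}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\Hc}{\dot{\mathcal{H}}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\qtq}[1]{\quad\text{#1}\quad}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Determining the target of wave maps]{Determination of the target manifold of wave maps\\ from the scattering map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the scattering map for wave maps on $\R^{1+d}$, $d\geq3$, restricted to an arbitrarily small ball in the critical Sobolev space, determines the universal cover of the target up to isometry. A potential that vanishes to fourth order at the vacuum is determined as well. The target may be any smooth complete manifold, with no analyticity or curvature bound. Both the Sobolev exponent and the passage to the cover are optimal.
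\end{abstract}

\maketitle

\section{Introduction}

We study wave maps with a potential in dimensions $d\geq 3$:
\begin{equation}\label{wm}
D^\alpha\partial_\alpha u=\nabla V(u).
\end{equation}
Here $u$ maps $\R^{1+d}$ into a Riemannian manifold $(M,g)$, $D$ is the Levi-Civita derivative along $u$, and indices are raised with $\operatorname{diag}(-1,1,\dots,1)$. This is the field equation for the Lagrangian $\frac12 g(\partial^\alpha u,\partial_\alpha u)+V(u)$. We regard the manifold, its metric, and the potential as unknown.

\begin{definition}[Admissible models]\label{D:admissible}
We call $(M,g,V,e)$ \emph{admissible} if $(M,g)$ is a smooth, connected, complete Riemannian $n$-manifold, $e:\R^n\to T_pM$ is an orthonormal frame at a point $p$ (the \emph{vacuum}), and $V\in C^\infty(M)$ satisfies $V(q)=\mathcal O(\operatorname{dist}(q,p)^4)$ as $q\to p$.
\end{definition}

The case $V=0$ is the usual wave map equation. Its scaling-critical regularity is $\dot H^{d/2}\times\dot H^{d/2-1}$, and smallness in this norm is the hypothesis of the global regularity theorems in \cite{Tao,ShatahStruwe,Tataru}.

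A solution that disperses to $p$ resembles free waves $\varphi_\pm$ as $t\to\pm\infty$. These take values in $T_pM$, which $e$ identifies with $\R^n$. The scattering map is $\S:\varphi_-\mapsto\varphi_+$, and its domain $\D$ consists of the free waves with Schwartz data that launch such a solution; see Definition~\ref{D:scatter}. Our main result identifies exactly what $\S$ knows about the model. A tilde denotes the lift to the universal cover.

\begin{theorem}\label{T}
Let $d\geq3$ and let $(M_j,g_j,V_j,e_j)$, $j=1,2$, be admissible $n$-dimensional models with scattering maps $\S_j$ and domains $\D_j$. The following are equivalent.
\begin{itemize}
\item[(i)] For some $\eta>0$, we have $\S_1(\varphi)=\S_2(\varphi)$ whenever
\[
\varphi\in\D_1\cap\D_2\qtq{and}\|(\varphi,\partial_t\varphi)(0)\|_{H^{d/2}\times H^{d/2-1}}<\eta.
\]
\item[(ii)] There is an isometry $F:\tilde M_1\to\tilde M_2$ with $dF\circ\tilde e_1=\tilde e_2$ and $\tilde V_1=\tilde V_2\circ F$.
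\item[(iii)] $\D_1=\D_2$ and $\S_1=\S_2$.
\end{itemize}
\end{theorem}

For example, small waves scatter trivially only if $M$ is flat everywhere and $V\equiv0$. We neither need nor claim that $\D_j$ contains a ball: each input used in the proof is shown to lie in both domains.

The exponent $\frac d2$ in (i) cannot be raised. If $s>\frac d2$, a free wave with small data in $H^s\times H^{s-1}$ is uniformly small. It therefore scatters trivially in every model that is flat and has $V=0$ near $p$, whatever the model looks like elsewhere.

The recovery of a nonlinearity from scattering data goes back to Morawetz and Strauss \cite{MorStr}. For analytic nonlinearities one can expand $\S$ about zero and read off Taylor coefficients; see also \cite{CarlesGallagher}. Analyticity was removed for scalar quintic-type wave equations in three dimensions by S\'a Barreto, Uhlmann, and Wang \cite{SBUW}, and under weaker regularity assumptions by Hu, Killip, and Vi\c{s}an \cite{HKV}. For Schr\"odinger equations it was removed in \cite{KMV,KMV2}. Recent work treats Hartree nonlinearities \cite{CKMV,CKMV2} and localized nonlinearities for the wave equation on the line \cite{CMS}. In these papers the solution takes values in a known vector space, and the nonlinearity contains no derivatives.

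Less is known about derivative nonlinearities with null structure, of which \eqref{wm} is the basic geometric example. Wang and Zhou \cite{WangZhou} recover a space-time metric, using a term that violates the null condition. Nathe and S\'a Barreto \cite{NSB} use oscillatory waves to recover a spatially localized coefficient in front of a null form.

The results closest to Theorem~\ref{T} concern the jet of the target metric at one point. For harmonic maps, Mu\~noz-Thon \cite{MT} recovers this jet from the Dirichlet-to-Neumann map, and hence the metric when it is analytic. In field theory, it is classical that changes of the field variables leave the $S$-matrix invariant \cite{KOS}. The converse problem is to reconstruct the target from the $S$-matrix. There one finds that amplitudes encode covariant derivatives of the curvature at the vacuum, and one leaves the vacuum by analytic continuation; see \cite{CCLS}. Theorem~\ref{T} solves the classical form of this converse problem for smooth admissible models. We know of no earlier result in which small-data scattering determines a non-analytic target, even near $p$.

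Our starting point is the method of Campos, Killip, Murphy, and Vi\c{s}an \cite{CKMV}, which builds on \cite{KMV,KMV2}. They pair the scattered wave with its input, replace the solution by the free evolution (the \emph{Born approximation}), and extract the unknown by varying the width of a Gaussian. For wave maps, the first two steps produce the functional
\begin{equation}\label{J}
\mathcal J_e(\varphi):=\iint\bigl\langle R_e(\varphi,\partial^\alpha\varphi)\partial_\alpha\varphi,\varphi\bigr\rangle\,dx\,dt,
\end{equation}
where $R_e$ is the curvature tensor at $p$, written in the frame $e$. This determines the curvature at $p$ and nothing more.

Rescaled Gaussians supply the rest. Let $\psi_\lambda$ be the free wave whose initial position is a Gaussian of height one and width $\lambda$. Given $v\in\R^n$, let $e'$ be the parallel transport of $e$ along the geodesic from $p$ to $\exp_p(ev)$. We prove that the wave map scattering maps at these two frames are related by
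\begin{equation}\label{soft-intro}
\S_{e'}(\varphi)=\lim_{\lambda\to\infty}\bigl[\S_e(\varphi+v\psi_\lambda)-v\psi_\lambda\bigr].
\end{equation}
Thus a wide Gaussian moves the vacuum. Gaussians of very different widths are almost orthogonal in $\dot H^{d/2}$, so travelling a distance $L$ in $k$ steps adds only $\mathcal O(L^2/k)$ to the squared norm. We can therefore evaluate \eqref{J} at the end of any broken geodesic without leaving the ball in (i). The Cartan--Ambrose--Hicks theorem then provides the isometry. Finally, a second Born approximation, tested against narrow Gaussians, yields $V$.

Formula \eqref{soft-intro} is a rigorous, non-perturbative counterpart of the geometric soft theorem for amplitudes \cite{CHP}, which is interpreted as parallel transport of the $S$-matrix in \cite{KLN}. Its proof perturbs the composition of a geodesic with a free wave; the stability of such solutions was first studied by Sideris \cite{Sideris}. The use of concentrated data to reach large amplitudes with small norm is taken from \cite{KMV,KMV2}.

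Our estimates do not cover $d=2$, nor potentials with quadratic or cubic terms at the vacuum.

Section~\ref{S:notation} sets up the function spaces and the geometric tools. Section~\ref{S:scatter} defines the scattering map and proves the two Born approximations. Section~\ref{S:Gaussian} evaluates \eqref{J} and proves \eqref{soft-intro}. Theorem~\ref{T} is proved in Section~\ref{S:proof}.

\section{Notation and preliminaries}\label{S:notation}

We write $\Box=-\partial_t^2+\Delta$ and $\langle t\rangle=(1+t^2)^{1/2}$. A \emph{Schwartz wave} is a solution of $\Box\varphi=0$ with Schwartz Cauchy data. We set $\varphi_\lambda(t,x)=\varphi(\frac t\lambda,\frac x\lambda)$. This rescaling preserves the Hilbert norm
\[
\|\varphi\|_{\Hc}^2:=\|\varphi(0)\|_{\dot H^{d/2}}^2+\|\partial_t\varphi(0)\|_{\dot H^{d/2-1}}^2.
\]
The letter $\psi$ is reserved for the Gaussian wave
\begin{equation}\label{psi}
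\psi(t)=\cos(t|\nabla|)\,e^{-|x|^2/4},\qquad c_0:=\|\psi\|_{\Hc}^2.
\end{equation}
Since a Gaussian has positive Fourier transform, $|\psi|\leq\psi(0,0)=1$. Moreover, $\psi_\lambda\rightharpoonup0$ weakly in $\Hc$ as $\lambda\to\infty$.

Let $Z$ denote any of the vector fields $\partial_\alpha$, $x_\alpha\partial_\beta-x_\beta\partial_\alpha$, and $x^\alpha\partial_\alpha$, and let $Z^I$ denote a product of $|I|$ of them. Recall that $[\Box,Z]\in\{0,2\Box\}$ and that $[Z,\partial_\alpha]$ is a constant vector field. We fix $N=d+2$ and write
\[
|f|_k=\sum_{|I|\leq k}|Z^If|\qtq{and}\bw=(w,\partial w),
\]
where $\partial$ is the space-time gradient. The free flow conserves
\[
\|w(t)\|_\E^2:=\|\bw(t)\|_{L^2}^2+\|\partial_tw(t)\|_{\dot H^{-1}}^2.
\]
We define
\[
\|w(t)\|_X=\sum_{|I|\leq N}\|Z^Iw(t)\|_\E\qtq{and}\|f(t)\|_Y=\bigl\||f|_N(t)\bigr\|_{L^2\cap L^{\frac{2d}{d+2}}}.
\]
The Banach space $X$ consists of those $w$ for which each $Z^Iw$, $|I|\leq N$, is bounded and continuous in time with respect to $\E$. Its norm is $\|w\|_X=\sup_t\|w(t)\|_X$. It contains all Schwartz waves, is preserved by rescaling, and embeds in $C^2$.

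Free waves $w_\pm$ are called the \emph{incoming} ($-$) and \emph{outgoing} ($+$) \emph{states} of $w$ if $\|(w-w_\pm)(t)\|_\E\to0$ as $t\to\pm\infty$. As $L^{\frac{2d}{d+2}}\hookrightarrow\dot H^{-1}$, both states exist when $w\in X$ and $\int\|\Box w\|_Y\,dt<\infty$. In that case, for any Schwartz wave $\chi$,
\begin{equation}\label{Duhamel}
\Omega(w_+-w_-,\chi)=-\iint\Box w\cdot\chi\,dx\,dt,\qquad\Omega(f,h):=\int\partial_tf\cdot h-f\cdot\partial_th\,dx.
\end{equation}

\begin{lemma}[Klainerman--Sobolev inequality, {\cite[Chapter~6]{Hormander}}]\label{L:KS}
Whenever the right-hand side is finite,
\[
(1+|t|+|x|)^{\frac{d-1}2}|f(t,x)|\lesssim\bigl\||f|_{(d+2)/2}(t)\bigr\|_{L^2}.
\]
\end{lemma}

Interpolating with $L^2$, we obtain
\begin{equation}\label{decay}
\bigl\||\bw|_{N/2}(t)\bigr\|_{L^r}\lesssim\langle t\rangle^{-(d-1)(\frac12-\frac1r)}\|w(t)\|_X\qtq{for}2\leq r\leq\infty.
\end{equation}
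For $d\geq 3$ and $r\geq2d$, the rate is at least $\langle t\rangle^{-2/3}$, which is square integrable. Placing two factors in $L_x^2$ and two in $L_x^\infty$ also gives
\begin{equation}\label{quartic}
\iint|\bw_1||\bw_2||\bw_3||\bw_4|\,dx\,dt\lesssim\prod_{j=1}^4\|w_j\|_X.
\end{equation}

\begin{lemma}\label{L:linear}
Let $\Box^{-1}f(t)=-\int_{-\infty}^t|\nabla|^{-1}\sin((t-s)|\nabla|)f(s)\,ds$. If $\int\|f\|_Y\,dt<\infty$, then $\Box^{-1}f\in X$ and
\[
\|\Box^{-1}f(t)\|_X\lesssim\int_{-\infty}^t\|f(s)\|_Y\,ds.
\]
\end{lemma}

\begin{proof}
Suppose first that $f$ has compact support. Then $Z^I\Box^{-1}f$ vanishes in the distant past, and its d'Alembertian is a linear combination of the $Z^{I'}f$ with $|I'|\leq|I|$. The energy estimate gives the claim. In general, multiply $f$ by cutoffs $\zeta(t/\rho,x/\rho)$ and let $\rho\to\infty$. The products converge to $f$ in $L^1_tY$ by dominated convergence.
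\end{proof}

\begin{lemma}\label{L:compose}
If $w\in X$ and $H$ is smooth with $H(0)=0$, then $H(w)\in X$ and $\|(H(w)-H'(0)w)(t)\|_X\to0$ as $|t|\to\infty$.
\end{lemma}

\begin{proof}
By the chain rule and \eqref{decay}, each $Z^I[H(w)-H'(0)w]$ with $|I|\leq N$, together with its gradient, is $\mathcal O(|\bw|_N|\bw|_{N/2})$. The norm of this product in $L^2\cap L^{\frac{2d}{d+2}}$ is controlled by $\|w\|_X\,\||\bw|_{N/2}(t)\|_{L^\infty\cap L^d}$, which tends to zero by \eqref{decay}.
\end{proof}

We turn to geometry. Our sign convention is that $\langle R(\xi,\zeta)\zeta,\xi\rangle$ is the sectional curvature when $\xi,\zeta$ are orthonormal. In the normal coordinates given by a frame $e$, the Christoffel symbols satisfy
\begin{equation}\label{Christoffel}
\Gamma(y)[\xi,\xi]=\tfrac23R_e(y,\xi)\xi+\mathcal O(|y|^2|\xi|^2).
\end{equation}

Given a frame $e$ at $p$ and $v\in\R^n$, let $\gamma(s)=\exp_p(sev)$, let $e(s)$ be the parallel frame along $\gamma$ with $e(0)=e$, and set
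\begin{equation}\label{E}
E(s,y)=\exp_{\gamma(s)}(e(s)y).
\end{equation}
For $s$ in a compact interval, $E(s,\cdot)$ is a chart on a fixed small ball of $\R^n$.

\begin{lemma}\label{L:chart}
Let $\phi$ be a scalar Schwartz wave and let $u=E(\phi,w)$ with $|w|$ small. Then
\[
(\partial_yE)^{-1}D^\alpha\partial_\alpha u=\Box w-\Q(\phi,w)\bigl[\partial^\alpha(\phi,w),\partial_\alpha(\phi,w)\bigr],
\]
where $\Q(s,y)$ is a smooth family of $\R^n$-valued symmetric bilinear forms on $\R\times\R^n$ that satisfies
\[
\Q(s,0)=0\qtq{and}v\cdot\Q(s,y)[(1,0),(1,0)]=\mathcal O(|y|^2).
\]
\end{lemma}

\begin{proof}
As $\Box\phi=0$, the chain rule gives the identity with $\Q=-(\partial_yE)^{-1}\nabla dE$. The entries of $\nabla dE$ are $D_a\partial_bE$, $D_s\partial_aE$, and $D_s\partial_sE$, where $a,b$ refer to $y$. At $y=0$ the first vanishes because $E(s,\cdot)$ is a normal chart, the second because $e(s)$ is parallel, and the third because $\gamma$ is a geodesic. At $y=0$ we also have
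\[
D_aD_s\partial_sE=D_sD_s\partial_aE+R(\partial_aE,\dot\gamma)\dot\gamma=R(\partial_aE,\dot\gamma)\dot\gamma.
\]
This is orthogonal to $\dot\gamma=e(s)v$, which proves the last assertion.
\end{proof}

We call the passage from $e$ to $e(1)$ the \emph{step with vector $v$}. A finite sequence of steps is parallel transport along a broken geodesic.

\begin{theorem}[Cartan--Ambrose--Hicks, \cite{Ambrose}, {\cite[Chapter~1]{CheegerEbin}}]\label{T:CAH}
Let $M_1,M_2$ be complete, simply connected Riemannian $n$-manifolds with orthonormal frames $e_1,e_2$. Suppose that $R_{e_1'}=R_{e_2'}$ whenever $e_1',e_2'$ arise from $e_1,e_2$ by the same finite sequence of steps. Then there is an isometry $F:M_1\to M_2$ with $dF\circ e_1=e_2$.
\end{theorem}

\section{Scattering and the Born approximation}\label{S:scatter}

The solutions we need have large range, and they will be perturbed by terms living at a much larger scale. We begin with a stability theorem that permits both features.

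\begin{definition}\label{D:cubic}
A smooth $\R^m$-valued function $G(t,x,\by)$, where $\by=(y,y_\alpha)\in\R^{m(d+2)}$, is \emph{cubic} if $G(t,x,0)=0$ and there is a bounded function $\beta\geq0$ in $L_t^2(L_x^\infty\cap L_x^{2d})$ such that
\[
|Z^I\partial_\by^kG(t,x,\by)|\leq C_\rho\,(\beta(t,x)+|\by|)^{\max\{3-k,0\}}
\]
for all $\rho>0$, $|\by|\leq\rho$, $|I|\leq N$, and $1\leq k\leq N+1$. Here $Z$ acts only on $(t,x)$. A family is \emph{uniformly cubic} if the constants $C_\rho$ and the norms of $\beta$ are uniformly bounded.
\end{definition}

\begin{theorem}\label{T:scatter}
Let $G$ be cubic.
\begin{itemize}
\item[(i)] Every solution $w\in X$ of $\Box w=G(t,x,\bw)$ satisfies $\int\|\Box w\|_Y\,dt<\infty$, and it is determined by its incoming state.
\item[(ii)] Let $w_0\in X$ and $\delta=\int\|\Box w_0-G(t,x,\bw_0)\|_Y\,dt$. If $\delta$ is small enough, there is a solution $w\in X$ with the same incoming state as $w_0$ and $\|w-w_0\|_X\lesssim\delta$.
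\end{itemize}
The constants in \textup{(ii)} are uniform over uniformly cubic families and bounded sets of $w_0$.
\end{theorem}

\begin{proof}
Set $\mu(t)=\|\beta(t)\|_{L^\infty\cap L^{2d}}+\langle t\rangle^{-2/3}$, so that $\mu\in L^2(\R)$. We claim that for $w,w'$ in a bounded subset of $X$,
\begin{equation}\label{Lip}
\|(G(\bw)-G(\bw'))(t)\|_Y\lesssim\mu(t)^2\|(w-w')(t)\|_X.
\end{equation}

Let $z=w-w'$ and apply $Z^I$ to $\int_0^1\partial_\by G(\bw'+\theta\bz)\bz\,d\theta$. By Definition~\ref{D:cubic}, the result is bounded by a sum of products of at least three factors. One factor has the form $|Z^{I'}\bz|$, and the others have the form $\beta$, $|Z^{I'}\bw|$, or $|Z^{I'}\bw'|$. Each product contains at most $N$ vector fields in total.

Among the factors other than $\beta$, place one with the most vector fields in $L^2$. Each of the remaining factors is either $\beta$ or is covered by \eqref{decay}. For the $L^2$ bound, place them all in $L^\infty$. For the $L^{\frac{2d}{d+2}}$ bound, place two in $L^{2d}$ and the rest in $L^\infty$. This proves \eqref{Lip}.

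Taking $w'=0$ gives the first claim in (i). If two solutions have the same incoming state, then $z=\Box^{-1}[G(\bw)-G(\bw')]$. Hence $z=0$ by Lemma~\ref{L:linear}, \eqref{Lip}, and Gronwall's inequality.

For (ii), let $\mathcal Tz=\Box^{-1}[G(\bw_0+\bz)-\Box w_0]$. On the unit ball of $X$, Lemma~\ref{L:linear} and \eqref{Lip} give a constant $C$ such that
\[
\|\mathcal T0\|_X\leq C\delta\qtq{and}\|(\mathcal Tz-\mathcal Tz')(t)\|_X\leq C\int_{-\infty}^t\mu(s)^2\|(z-z')(s)\|_X\,ds.
\]
Thus $\mathcal T$ has Lipschitz constant $\frac12$ with respect to the equivalent norm
\[
\sup_t\,\exp\Bigl\{-2C\int_{-\infty}^t\mu^2\Bigr\}\|z(t)\|_X.
\]
For small $\delta$, the ball of radius $2C\delta$ in this norm lies in the unit ball of $X$ and is preserved by $\mathcal T$. Its fixed point $z$ gives the solution $w=w_0+z$.
\end{proof}

To apply this to \eqref{wm}, we embed the target. Let $e$ be a frame at a point $q$. A smooth proper embedding $\iota:M\to\R^m$, not necessarily isometric, is \emph{adapted} to $e$ if $\iota(\exp_q(ey))=(y,0)$ for small $y$. We identify $\R^n$ with $\R^n\times\{0\}$.

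Adapted embeddings exist. Take any proper embedding $\iota_0$, and a cutoff $0\leq\zeta\leq1$ that is supported in the normal chart $y$ and equals one near $q$. Then $\iota=(\zeta y,1-\zeta,(1-\zeta)\iota_0)$ is adapted. Note that $\iota(M)$ coincides with $\R^n$ near the origin.

Consider an equation $D^\alpha\partial_\alpha u=f(t,x,u,\partial u)$ on $M$, with $f$ smooth. We call $\Box w=G(t,x,\bw)$ an \emph{extension} of it if the two equations are equivalent for $w=\iota\circ u$, and $G$ takes values in $\R^n$ whenever $|y|$ is below a fixed threshold.

\begin{lemma}\label{L:stay}
If $w\in X$ solves an extension and has an $\R^n$-valued incoming state, then $w$ takes values in $\iota(M)$.
\end{lemma}

\begin{proof}
In the distant past $w$ is uniformly small, by \eqref{decay}. There its last $m-n$ components are free waves with zero incoming state. They therefore vanish, and so $w$ takes values in $\iota(M)$ at such times.

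In local coordinates, the equation on $M$ is a semilinear wave system. Hence Cauchy data tangent to $\iota(M)$ launch local $\iota(M)$-valued solutions, and these agree with $w$ by uniqueness in light cones. Since $\iota(M)$ and its tangent bundle are closed, a continuity argument in each backward light cone completes the proof.
\end{proof}

It is convenient to insert a coupling constant $\eps\in[0,1]$:
\begin{equation}\label{wme}
D^\alpha\partial_\alpha u=\eps\nabla V(u).
\end{equation}
When $\eps>0$, the frame $e$ is always that of Definition~\ref{D:admissible}. When $\eps=0$, we allow any orthonormal frame at any point. For $w=\iota\circ u$, equation \eqref{wme} reads
\begin{equation}\label{ext}
\Box w=A(w)[\partial^\alpha w,\partial_\alpha w]+\eps B(w),\qquad A=\nabla d\iota,\quad B=d\iota(\nabla V).
\end{equation}
We extend $A$ and $B$ to $\R^m$. Near the origin we do so by ignoring the last $m-n$ components of all arguments; elsewhere we use a tubular neighborhood and a partition of unity. Near the origin $A=-\Gamma$, so $A(0)=0$. If $\eps>0$, we also have $B(y)=\mathcal O(|y|^3)$. Thus \eqref{ext} is a uniformly cubic family of extensions, with $\beta=0$.

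\begin{definition}\label{D:scatter}
Let $\D_e^\eps$ be the set of $\R^n$-valued Schwartz waves $\varphi$ for which \eqref{wme} has a solution $u$ such that $\iota\circ u$ belongs to $X$ and has incoming state $\varphi$. We define $\S_e^\eps(\varphi)$ to be the outgoing state of $\iota\circ u$. The \emph{scattering map} of an admissible model is $\S=\S_e^1$, with domain $\D=\D_e^1$.
\end{definition}

By Theorem~\ref{T:scatter}(i), $u$ is unique and the outgoing state exists. This state is $\R^n$-valued, because $\iota\circ u$ is $\R^n$-valued at large times. The definition does not depend on $\iota$. Indeed, any other adapted embedding has the form $H\circ\iota$, where $H$ is smooth and is the identity on $\R^n$ near the origin, so Lemma~\ref{L:compose} applies.

\begin{lemma}\label{L:cover}
An admissible model and its universal cover have the same scattering map, with the same domain.
\end{lemma}

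\begin{proof}
By Lemma~\ref{L:compose}, a solution on $\tilde M$ as in Definition~\ref{D:scatter} projects to one on $M$ with the same states.

Conversely, let $u$ be such a solution on $M$. By Lemma~\ref{L:KS}, $u\to p$ at space-time infinity. The space $\R^{1+d}$ is simply connected and the exterior of a ball in it is connected, so $u$ has a lift $\tilde u$ that tends to $\tilde p$. Outside a compact set we have $\tilde\iota\circ\tilde u=\iota\circ u\in\R^n$, and everywhere $\tilde\iota\circ\tilde u$ is locally a smooth function of $\iota\circ u$. Hence $\tilde\iota\circ\tilde u$ belongs to $X$ and has the same states.
\end{proof}

We need two Born approximations: one in the amplitude, about the vacuum, and one in the coupling constant, about a geodesic solution.

\begin{proposition}[Born approximation]\label{P:Born}\leavevmode
\begin{itemize}
\item[(i)] Let $e$ be any orthonormal frame and $\varphi$ an $\R^n$-valued Schwartz wave. For small $\delta>0$ we have $\delta\varphi\in\D_e^0$ and
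\[
\Omega\bigl(\S_e^0(\delta\varphi)-\delta\varphi,\varphi\bigr)=\tfrac23\delta^3\mathcal J_e(\varphi)+\mathcal O(\delta^4).
\]
\item[(ii)] Let $(M,g,V,e)$ be admissible and $\varphi\in\D_e^0$. For small $\eps>0$ we have $\varphi\in\D_e^\eps$ and $\|\S_e^\eps(\varphi)-\S_e^0(\varphi)\|_\E\lesssim\eps$.
\item[(iii)] In the same model, let $v\in\R^n$, $\gamma(s)=\exp_p(sev)$, and let $\phi,\chi$ be scalar Schwartz waves. Then $v\phi\in\D_e^0$ and
\[
\Omega\bigl(\S_e^\eps(v\phi)-v\phi,v\chi\bigr)=-\eps\iint(V\circ\gamma)'(\phi)\,\chi\,dx\,dt+\mathcal O(\eps^2).
\]
\end{itemize}
\end{proposition}

\begin{proof}
(i) The function $w_0=\delta\varphi$ solves \eqref{ext} with $\eps=0$ up to an error of size $\mathcal O(\delta^3)$ in $L_t^1Y$. Theorem~\ref{T:scatter} and Lemma~\ref{L:stay} give a wave map $w$ with incoming state $\delta\varphi$ and $\|w-\delta\varphi\|_X\lesssim\delta^3$. It remains in the normal chart, so $\Box w=-\Gamma(w)[\partial^\alpha w,\partial_\alpha w]$. The expansion follows from \eqref{Duhamel}, \eqref{Christoffel}, and \eqref{quartic}.

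(ii) Let $u_0$ be the wave map with incoming state $\varphi$. Then $\iota\circ u_0$ solves \eqref{ext} up to an error of size $\mathcal O(\eps)$ in $L^1_tY$, by \eqref{Lip} applied to $B$. Theorem~\ref{T:scatter} and Lemma~\ref{L:stay} give a solution $u_\eps$ of \eqref{wme} with the same incoming state, for which
\begin{equation}\label{z}
z:=\iota\circ u_\eps-\iota\circ u_0\qtq{satisfies}\|z\|_X\lesssim\eps.
\end{equation}

(iii) The map $u_0=\gamma(\phi)$ is a wave map. By Lemma~\ref{L:compose}, $\iota\circ u_0\in X$ and both of its states equal $v\phi$. Let $u_\eps$ and $z$ be as in \eqref{z}. Since $z$ is uniformly small, we may write $u_\eps=E(\phi,w)$ with $w=H(\phi,z)$. Here $H$ is smooth, $H(s,0)=0$, and $\partial_zH(0,0)$ is the identity on $\R^n$. Consequently $|\bw|\lesssim|\bz|$. By Lemma~\ref{L:compose}, the states of $w$ are $w_-=0$ and $w_+=\S_e^\eps(v\phi)-v\phi$.

Lemma~\ref{L:chart} gives
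\[
\Box w=\Q(\phi,w)\bigl[\partial^\alpha(\phi,w),\partial_\alpha(\phi,w)\bigr]+\eps f(\phi,w),\qquad f=(\partial_yE)^{-1}\nabla V(E).
\]
The function $f$ vanishes to third order at $(0,0)$, and $v\cdot f(s,0)=(V\circ\gamma)'(s)$. Using both properties of $\Q$, we find
\[
\bigl|v\cdot\Box w-\eps(V\circ\gamma)'(\phi)\bigr|\lesssim|\bz|^2\bigl(|\bz|+|\partial\phi|\bigr)+\eps|\bz|\bigl(|\bz|+|\phi|\bigr)^2.
\]
By \eqref{quartic} and \eqref{z}, the integral of the right-hand side against $|\chi|$ is $\mathcal O(\eps^2)$. The claim now follows from \eqref{Duhamel}.
\end{proof}

\section{The scattering map on explicit inputs}\label{S:Gaussian}

We first check that the null structure does not erase the curvature from \eqref{J}.

\begin{lemma}\label{L:curvature}
There are real Schwartz waves $a,b$ and a constant $\kappa>0$ such that, for every frame $e$ and all $\xi,\zeta\in\R^n$,
\[
\mathcal J_e(a\xi+b\zeta)=-\kappa\,\langle R_e(\xi,\zeta)\zeta,\xi\rangle.
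\]
In particular, $\mathcal J_e$ determines $R_e$.
\end{lemma}

\begin{proof}
Let $j_\alpha=a\partial_\alpha b-b\partial_\alpha a$. By the symmetries of the curvature tensor, the integrand in \eqref{J} equals $\langle R_e(\xi,\zeta)\zeta,\xi\rangle\,j^\alpha j_\alpha$. Integrating by parts, with no boundary terms by \eqref{decay}, we obtain
\[
\iint a^2\,\partial^\alpha b\,\partial_\alpha b=\iint b^2\,\partial^\alpha a\,\partial_\alpha a=-2\iint ab\,\partial^\alpha a\,\partial_\alpha b.
\]
Since $\Box(ab)=2\partial^\alpha a\,\partial_\alpha b$ and $ab\in H^2(\R^{1+d})$, Plancherel's theorem gives
\begin{equation}\label{jj}
\iint j^\alpha j_\alpha=-3\iint ab\,\Box(ab)=-3\iint(\tau^2-|k|^2)\,|\widehat{ab}(\tau,k)|^2\,dk\,d\tau.
\end{equation}

Now choose $a+ib=f:=e^{it|\nabla|}h$, where $0\neq\hat h\in C_c^\infty(\R^d\setminus\{0\})$. By the triangle inequality, the space-time Fourier transform of $f^2$ is supported in $\{\tau\geq|k|\}$, and that of $\bar f^2$ in the opposite cone. Thus $ab=\frac1{4i}(f^2-\bar f^2)$ is nonzero and has Fourier support in $\{|\tau|\geq|k|\}$. It follows that \eqref{jj} is strictly negative. The last assertion holds because sectional curvatures determine the curvature tensor.
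\end{proof}

The next proposition is the precise form of \eqref{soft-intro}. It does not require $\varphi$ or $v$ to be small.

\begin{proposition}[Wide Gaussians move the vacuum]\label{P:soft}
Let $e$ be an orthonormal frame on a complete manifold, and let $e'$ arise from $e$ by the step with vector $v$. If $\varphi\in\D_{e'}^0$, then $\varphi+v\psi_\lambda\in\D_e^0$ for all large $\lambda$, and
\[
\lim_{\lambda\to\infty}\bigl\|\S_e^0(\varphi+v\psi_\lambda)-v\psi_\lambda-\S_{e'}^0(\varphi)\bigr\|_\E=0.
\]
\end{proposition}

One error term in the proof is scale invariant. To show that it is small, we use the concentration of waves near the light cone.

\begin{lemma}\label{L:shell}
Suppose $w\in X$ and $\int\|\Box w\|_Y\,dt<\infty$. Then
\[
\lim_{\rho\to\infty}\,\sup_{t}\,\bigl\||w|_N(t)\bigr\|_{L^2(||x|-|t||>\rho)}=0.
\]
\end{lemma}

\begin{proof}
Consider free waves whose data have Fourier transforms in $C_c^\infty(\R^d\setminus\{0\})$. By stationary phase, they are $\mathcal O(\langle t\rangle^{-\frac{d-1}2}\langle|x|-|t|\rangle^{-k})$ for every $k$. Their $L^2$ norms on $\{||x|-|t||>\rho\}$ therefore tend to zero uniformly in $t$. By density, the same holds for every free wave of finite $\E$ norm. Each $Z^Iw$ with $|I|\leq N$ approaches such waves in $L^2$ as $t\to\pm\infty$, and on bounded time intervals it ranges over a precompact subset of $L^2$.
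\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:soft}]
Let $E$ be as in \eqref{E}, so that $e'=e(1)$. Let $\iota$ be adapted to $e'$, and let $w_0=\iota\circ u_0\in X$ be the wave map with incoming state $\varphi$.

\smallskip\noindent\emph{Step 1: Factoring out the Gaussian.}
Let $\zeta(y)$ be a cutoff with small support that equals one near $y=0$. For $|s|\leq2$, consider the vector field on $M$ that equals $\zeta(y)\partial_sE(s,y)$ at the point $E(s,y)$ and vanishes outside this chart. Its flow, started at $s=1$, is a family of diffeomorphisms $\Phi_s=\Phi(s,\cdot)$ of $M$ with
\[
\Phi_1=\operatorname{id}\qtq{and}\Phi_s(E(1,y))=E(s,y)\quad\text{for small }y.
\]

We seek a wave map of the form $u=\Phi(\psi_\lambda,\iota^{-1}w)$. By the chain rule and $\Box\psi_\lambda=0$, such a $u$ is a wave map if and only if
\begin{equation}\label{twisted}
\Box w=G_\lambda(t,x,\bw):=\Q(\psi_\lambda,w)\bigl[\partial^\alpha(\psi_\lambda,w),\partial_\alpha(\psi_\lambda,w)\bigr],
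\end{equation}
where $\Q=\nabla d\iota-d\iota\,(d\Phi_s)^{-1}\nabla d\Phi$. For small $w$ we have $u=E(\psi_\lambda,w)$, so there $\Q$ is the form from Lemma~\ref{L:chart}. We extend $\Q$ to $\R^m$ in the same way as $A$ in \eqref{ext}. Then \eqref{twisted} is an extension in the sense of Lemma~\ref{L:stay}, and $\Q(s,0)=0$ for all $s$. As $\Phi_1=\operatorname{id}$, we also have
\begin{equation}\label{limit}
\Box w_0=\Q(1,w_0)\bigl[(0,\partial^\alpha w_0),(0,\partial_\alpha w_0)\bigr].
\end{equation}

The homogeneous vector fields commute with rescaling, and each translation gains a factor $\lambda^{-1}$. Hence, for $\lambda\geq1$,
\[
|\psi_\lambda|_N\lesssim1\qtq{and}|\partial\psi_\lambda|_N\leq\beta_\lambda:=\lambda^{-1}\beta_1(\tfrac t\lambda,\tfrac x\lambda),\qtq{where}\beta_1=|\partial\psi|_N.
\]
Applying \eqref{decay} to the Schwartz waves $Z^I\partial\psi$ gives
\begin{equation}\label{beta}
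\lambda^{\frac12}\|\beta_\lambda(t)\|_{L^\infty}+\|\beta_\lambda(t)\|_{L^{2d}}\lesssim\lambda^{-\frac12}\langle t/\lambda\rangle^{-\frac23}.
\end{equation}
The right-hand side is bounded in $L_t^2$ uniformly in $\lambda$. Together with $\Q(s,0)=0$, this shows that the family $G_\lambda$ is uniformly cubic.

\smallskip\noindent\emph{Step 2: The error.}
We claim that
\begin{equation}\label{error}
\delta_\lambda:=\int\|\Box w_0-G_\lambda(t,x,\bw_0)\|_Y\,dt\to0\qtq{as}\lambda\to\infty.
\end{equation}
From \eqref{twisted}, \eqref{limit}, and $\Q(s,0)=0$, we obtain the pointwise bound
\begin{equation}\label{three}
|\Box w_0-G_\lambda(\bw_0)|_N\lesssim|\psi_\lambda-1|_N|\bw_0|_N|\bw_0|_{N/2}^2+\beta_\lambda|\bw_0|_N|\bw_0|_{N/2}+\beta_\lambda^2|w_0|_N.
\end{equation}
We estimate each term in $L_t^1(L_x^2\cap L_x^{\frac{2d}{d+2}})$.

By \eqref{decay}, $|\bw_0|_N|\bw_0|_{N/2}^2$ belongs to this space. The factor $|\psi_\lambda-1|_N$ is bounded, and it tends to zero pointwise because $\psi(0,0)=1$. So the first term tends to zero by dominated convergence.

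By \eqref{decay} and \eqref{beta}, the second term contributes at most a multiple of
\[
\int\lambda^{-\frac12}\langle t/\lambda\rangle^{-\frac23}\langle t\rangle^{-\frac23}\,dt\lesssim\lambda^{-\frac16}.
\]

The third term is $\mathcal O(\lambda^{-1})$ in $L_t^1L_x^2$, by \eqref{beta}. For the other norm, we split space at $||x|-|t||=\rho$, apply H\"older's inequality, and rescale:
\[
\bigl\|\beta_\lambda^2|w_0|_N\bigr\|_{L_t^1L_x^{\frac{2d}{d+2}}}\lesssim\sup_t\bigl\||w_0|_N(t)\bigr\|_{L^2(||x|-|t||>\rho)}+\int\|\beta_1(t)\|_{L^{2d}(||x|-|t||\leq\rho/\lambda)}^2\,dt.
\]
For fixed $\rho$, the integral tends to zero as $\lambda\to\infty$, by dominated convergence. The supremum tends to zero as $\rho\to\infty$, by Lemma~\ref{L:shell}. This proves \eqref{error}.

\smallskip\noindent\emph{Step 3: The asymptotic states.}
For large $\lambda$, Theorem~\ref{T:scatter} and Lemma~\ref{L:stay} now give an $\iota(M)$-valued solution $w\in X$ of \eqref{twisted} with
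\[
w_-=\varphi\qtq{and}\|w_+-\S_{e'}^0(\varphi)\|_\E\lesssim\delta_\lambda.
\]
Then $u=\Phi(\psi_\lambda,\iota^{-1}w)$ is a global wave map. Let $\iota_e$ be adapted to $e$. We have $\iota_e\circ u=H(\psi_\lambda,w)$ for a smooth function $H$ that equals $\iota_e(E(s,y))$ at small $(s,y)\in\R\times\R^n$. Thus $H(0,0)=0$ and $H'(0,0)(s,y)=sv+y$ for $y\in\R^n$. By Lemma~\ref{L:compose}, $\iota_e\circ u$ belongs to $X$ and has states $v\psi_\lambda+w_\pm$. This is the assertion of the proposition.
\end{proof}

\section{Proof of the main result}\label{S:proof}

\begin{proof}[Proof of Theorem~\ref{T}]
An isometry that matches the frames and the potentials preserves the scattering map. So Lemma~\ref{L:cover} shows that (ii) implies (iii). Clearly (iii) implies (i).

Assume (i). By Lemma~\ref{L:cover}, we may suppose that $M_1$ and $M_2$ are simply connected.

\smallskip\noindent\emph{Step 1: Removing the potential.}
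Let $\varphi\in\D_{e_1}^0\cap\D_{e_2}^0$ with $\|\varphi\|_{\Hc}<\eta$. By Proposition~\ref{P:Born}(ii), $\varphi\in\D_{e_1}^\eps\cap\D_{e_2}^\eps$ for small $\eps=\sigma^2$. If $u$ solves \eqref{wme}, then $u(\frac t\sigma,\frac x\sigma)$ solves \eqref{wm}. Hence
\[
\varphi_\sigma\in\D_j\qtq{and}\S_j(\varphi_\sigma)=[\S_{e_j}^\eps(\varphi)]_\sigma.
\]
As $\sigma\to0$, the $H^{d/2}\times H^{d/2-1}$ norm of the data of $\varphi_\sigma$ converges to $\|\varphi\|_{\Hc}<\eta$. Thus (i) gives
\begin{equation}\label{agree}
\S_{e_1}^\eps(\varphi)=\S_{e_2}^\eps(\varphi)\qtq{for all sufficiently small}\eps>0.
\end{equation}

For $r>0$, say that orthonormal frames $f_1$ on $M_1$ and $f_2$ on $M_2$ are \emph{$r$-matched} if
\[
\S_{f_1}^0(\varphi)=\S_{f_2}^0(\varphi)\qtq{for all}\varphi\in\D_{f_1}^0\cap\D_{f_2}^0\qtq{with}\|\varphi\|_{\Hc}^2<r.
\]
Letting $\eps\to0$ in \eqref{agree} and using Proposition~\ref{P:Born}(ii), we see that $e_1,e_2$ are $\eta^2$-matched.

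\smallskip\noindent\emph{Step 2: Moving the vacuum.}
Let $f_1,f_2$ be $r$-matched, and let $f_1',f_2'$ arise from them by the step with vector $v$. We claim that $f_1',f_2'$ are again $r$-matched.

Suppose first that $c_0|v|^2<r$, with $c_0$ as in \eqref{psi}. Let $\varphi\in\D_{f_1'}^0\cap\D_{f_2'}^0$ satisfy $\|\varphi\|_{\Hc}^2<r-c_0|v|^2$. Since $\psi_\lambda\rightharpoonup0$,
\[
\lim_{\lambda\to\infty}\|\varphi+v\psi_\lambda\|_{\Hc}^2=\|\varphi\|_{\Hc}^2+c_0|v|^2<r.
\]
For large $\lambda$, Proposition~\ref{P:soft} shows that $\S_{f_1}^0$ and $\S_{f_2}^0$ are both defined at $\varphi+v\psi_\lambda$, and so they agree there. Passing to the limit in that proposition gives $\S_{f_1'}^0(\varphi)=\S_{f_2'}^0(\varphi)$. Thus $f_1',f_2'$ are $(r-c_0|v|^2)$-matched.

For general $v$, the step with vector $v$ is the composition of $k$ steps with vector $v/k$. For large $k$, we may apply the previous paragraph $k$ times and conclude that $f_1',f_2'$ are $(r-c_0|v|^2/k)$-matched. Letting $k\to\infty$ proves the claim.

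\smallskip\noindent\emph{Step 3: The metric.}
Let $e_1',e_2'$ arise from $e_1,e_2$ by the same finite sequence of steps. By Steps 1 and 2, they are $\eta^2$-matched. Proposition~\ref{P:Born}(i) then gives $\mathcal J_{e_1'}=\mathcal J_{e_2'}$, and Lemma~\ref{L:curvature} gives $R_{e_1'}=R_{e_2'}$. Theorem~\ref{T:CAH} provides an isometry $F$ with $dF\circ e_1=e_2$. We use $F$ to identify the two manifolds and their frames, which we now call $M$ and $e$.

\smallskip\noindent\emph{Step 4: The potential.}
Fix a unit vector $v\in\R^n$ and set
\[
h(s)=(V_1-V_2)(\exp_p(sev)),\qtq{so that}h(s)=\mathcal O(s^4)\quad\text{as }s\to0.
\]
By \eqref{agree} and Proposition~\ref{P:Born}(iii),
\[
\iint h'(\phi)\,\chi\,dx\,dt=0
\]
for all scalar Schwartz waves $\phi,\chi$ with $\|\phi\|_{\Hc}<\eta$. We replace $\phi$ by $\phi+\theta\chi$ and differentiate three times at $\theta=0$. This is justified by \eqref{quartic}, since $|h^{(k)}(s)|\lesssim|s|^{4-k}$ on bounded sets for $k\leq4$. We obtain $\iint h^{(4)}(\phi)\chi^4=0$. Choosing $\chi=\psi_\sigma$ gives
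\[
0=\lim_{\sigma\to0}\sigma^{-d-1}\iint h^{(4)}(\phi)\,\psi_\sigma^4\,dx\,dt=h^{(4)}(\phi(0,0))\iint\psi^4\,dx\,dt.
\]

Every real number $s$ occurs as $\phi(0,0)$. Indeed, the wave $\phi=\frac sk\sum_{j=1}^k\psi_{\lambda^j}$ has $\phi(0,0)=s$, and $\|\phi\|_{\Hc}^2\to c_0s^2/k$ as $\lambda\to\infty$. This limit is less than $\eta^2$ for large $k$.

Hence $h^{(4)}\equiv0$. Since $h(s)=\mathcal O(s^4)$, it follows that $h\equiv0$. By the Hopf--Rinow theorem, the geodesics from $p$ cover $M$. Therefore $V_1=V_2$, which proves (ii).
\end{proof}

\end{document}
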